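\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\H{\mathcal{H}}
\def\V{\mathcal{V}}
\def\P{\mathcal{P}}
\def\G{\mathcal{G}}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}

\title{Uniqueness of extremizers for the wave equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the $L^6$ Strichartz inequality for the wave equation in two space dimensions has exactly one extremizer up to symmetries. The extremizer is radial and has zero initial velocity, and the optimal constant lies between $0.6659$ and $0.6665$. The proof uses the second variation to place every extremizer near an explicit solution, and multilinear convolution estimates to show that the problem is strictly convex there.
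\end{abstract}

\section{Introduction}

Let $u$ be a solution of the wave equation $\partial_t^2u=\Delta u$ on $\R^{1+2}$, and set
$$\|u\|^2:=\|(-\Delta)^{1/4}u(0)\|_{L^2(\R^2)}^2+\|(-\Delta)^{-1/4}\partial_tu(0)\|_{L^2(\R^2)}^2.$$
The Strichartz inequality \cite{S} asserts that
\begin{equation}\label{Str}
\|u\|_{L^6(\R^{1+2})}\leq \mathbf{C}\,\|u\|,
\end{equation}
where $\mathbf C<\infty$ stands for the optimal constant. This is the $L^2\to L^6$ Fourier extension inequality for the double cone in $\R^3$. A nonzero solution for which \eqref{Str} is an equality is called an extremizer.

Foschi \cite{F} found the optimal constants and the extremizers for the one-sheeted cones in $\R^3$ and $\R^4$, and for the double cone in $\R^4$. For \eqref{Str}, his argument gives $\mathbf C^6\leq \frac{25}{64\pi}$. He proposed that in every space dimension $d$ the solution with initial data $((1+|x|^2)^{-(d-1)/2},0)$ is an extremizer. Negro \cite{N} disproved this for all even $d$ by showing that this solution is not a critical point; see also \cite{GN} and the survey \cite{NOT}. For $d=2$, these results amount to
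\begin{equation}\label{known}
35<128\pi\,\mathbf C^6\leq 50.
\end{equation}
Ramos \cite{R} proved that extremizers for \eqref{Str} exist, by a compactness argument which does not describe them.

Thus \eqref{Str} is the one case among these four cones in which the extremizers have not been classified. As far as we know, neither their uniqueness nor their symmetry has been established in any even dimension. We settle both questions for $d=2$. Uniqueness is understood in the following sense.

\begin{definition}
Two solutions $u,v$ are equivalent if $v(z)=c\,u(\lambda\mathcal Lz+z_0)$ for some $c\in\C\setminus\{0\}$, $\lambda>0$, $z_0\in\R^{1+2}$, and some Lorentz transformation $\mathcal L$.
\end{definition}

\noindent Equivalent solutions have the same ratio $\|u\|_6/\|u\|$. We can now state the result.

\begin{theorem}\label{main}
The extremizers for \eqref{Str} are exactly the solutions equivalent to a single solution $u_\star$. This solution is real and radial, and its initial data are
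$$u_\star(0,x)=\frac{1}{\sqrt{1+|x|^2}}\Big(1+\sum_{n\geq 2}v_nP_n\Big(\frac{1-|x|^2}{1+|x|^2}\Big)\Big),\qquad \partial_tu_\star(0,x)=0,$$
where $P_n$ are the Legendre polynomials, $v_n\in\R$, and $0<\sum v_n^2<\frac1{100}$. Moreover,
\begin{equation}\label{bounds}
35.07<128\pi\,\mathbf C^6<35.23,
\end{equation}
and so $0.6659<\mathbf C<0.6665$.
\end{theorem}

\noindent We do not obtain closed formulas for $\mathbf C$ or $u_\star$. Both are determined by a uniformly convex minimization problem, as explained at the end of the paper.

\medskip
{\bf Notation.}
The mean value of $h$ over a set $E$ is written $\av_E h$. Lebesgue norms on $\mathbb S^2$ and on $M:=(\R/2\pi\Z)\times\mathbb S^2$ refer to the normalized measures. We put $d_n:=2n+1$ and $w_n:=4^{-n}\binom{2n}{n}$, and recall Wallis' inequalities $\pi n\leq w_n^{-2}\leq \pi d_n/2$. Optimal constants are set in bold type.

\section{Proof of Theorem \ref{main}}

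Let us first reduce to real solutions. If $u=u_1+iu_2$ with $u_1,u_2$ real, then
$$\|u\|_6^2=\|u_1^2+u_2^2\|_3\leq\|u_1\|_6^2+\|u_2\|_6^2,\qquad \|u\|^2=\|u_1\|^2+\|u_2\|^2.$$
So $\mathbf C$ is also optimal for real solutions. Suppose that $u$ is an extremizer and $u_1,u_2\neq0$. Then $u_1,u_2$ are extremizers, $|u_1|=c|u_2|$ for some $c>0$, and hence $\|u_1\|=c\|u_2\|$. The solutions $u_\pm:=(u_1\pm cu_2)/2$ are orthogonal and satisfy $u_+u_-=0$. Therefore
$$\mathbf C^6(\|u_+\|^2+\|u_-\|^2)^3=\|u_1\|_6^6=\|u_+\|_6^6+\|u_-\|_6^6\leq\mathbf C^6(\|u_+\|^6+\|u_-\|^6),$$
and one of $u_\pm$ vanishes. Thus every extremizer is a multiple of a real one. From now on all solutions are real.

We use two descriptions of a solution. The first is the Fourier representation
$$u(t,x)=\frac1{2\pi}\re\int_{\R^2}e^{i(t|\xi|+x\cdot\xi)}f(\xi)\,d\mu(\xi),\qquad d\mu=\frac{d\xi}{|\xi|},\qquad \|u\|=\|f\|_{L^2(\mu)}.$$
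We call $f$ the amplitude of $u$, and also regard $\mu$ as a measure on the cone $\{(|\xi|,\xi)\}\subset\R^3$.

The second is the Penrose transform, which was applied to this problem in \cite{N}. Define
\begin{equation}\label{Penrose}
T\pm\rho=2\arctan(t\pm|x|),\qquad \omega=(\omega_0,\omega_1,\omega_2)=\Big(\cos\rho,\ \frac{x}{|x|}\sin\rho\Big)\in\mathbb S^2,
\end{equation}
and $\Omega:=\cos T+\cos\rho$. The map $(t,x)\mapsto(T,\omega)$ takes $\R^{1+2}$ onto $\P:=\{\Omega>0\}\subset M$, and has Jacobian $\Omega^3$. Let $\H$ be the Hilbert space of sums
$$F=\sum_{n\geq0}F_n,\qquad F_n=e^{inT}Y_n(\omega),\qquad \|F\|^2:=\sum_{n\geq0}d_n\|Y_n\|_2^2<\infty,$$
where $Y_n$ is a complex spherical harmonic of degree $n$. Write $\widetilde F:=\re(e^{iT/2}F)$, with $|T|<\pi$. The formula $u=(\Omega/2)^{1/2}\widetilde F$ gives a real-linear bijection between $\H$ and the solutions with $\|u\|<\infty$. It satisfies
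$$\|u\|^2=\pi\|F\|^2,\qquad \|u\|_6^6=\frac{\pi^2}{128}\,\Phi(F),\qquad\textrm{where }\ \Phi(F):=64\av_\P\widetilde F^6;$$
see \cite{N} for these facts. We identify $u$ with $F$. In these terms,
$$\mathbf S:=128\pi\,\mathbf C^6=\sup_{F\neq0}\Phi(F)\|F\|^{-6}.$$
Since $(\Omega/2)^{1/2}e^{iT/2}=((1-it)^2+|x|^2)^{-1/2}$, a constant $F=c\in\C$ corresponds to the amplitude $ce^{-|\xi|}$. In particular, $F=1$ is Foschi's solution. Taking inner products with the solutions $F=1$ and $F=i$, we find that in general
\begin{equation}\label{F0}
F_0=\frac1\pi\int f(\xi)e^{-|\xi|}\,d\mu(\xi).
\end{equation}

Let $\V:=\{V\in\H:V_0=V_1=0\}$. We shall derive Theorem \ref{main} from the following statement.

\begin{theorem}\label{modified}
Let $B:=\{V\in\V:\|V\|\leq\frac1{10}\}$, and for $\lambda\geq35$ and $V\in\V$ let
$$E_\lambda(V):=\lambda(1+\|V\|^2)^3-\Phi(1+V).$$
Then every extremizer is equivalent to $1+V$ for some $V\in\V$ with $\|V\|<\frac1{10}$. The function $E_\lambda$ is uniformly convex on $B$. Finally, $35.07<\mathbf S<35.23$.
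\end{theorem}

Indeed, $E_{\mathbf S}$ is nonnegative, and it vanishes at $V$ precisely when $1+V$ is an extremizer. Extremizers exist by \cite{R}. So Theorem \ref{modified} shows that $E_{\mathbf S}$ has exactly one zero $V_\star$ in $B$, and that every extremizer is equivalent to $1+V_\star$. Rotations about the $\omega_0$-axis and the map $F(T,\omega)\mapsto\overline{F(-T,\omega)}$ preserve $B$ and $E_{\mathbf S}$, so they fix $V_\star$. Hence
$$V_\star=\sum_{n\geq2}v_ne^{inT}P_n(\cos\rho),\qquad v_n\in\R,\qquad \|V_\star\|^2=\sum v_n^2.$$
We will see that $\Phi(1)=35$, so $V_\star\neq0$. Setting $t=0$ yields Theorem \ref{main}.

The plan for Theorem \ref{modified} is as follows. We write $\Phi$ as a multiple of the functional for the one-sheeted cone, minus a convex function. The former is controlled by refinements of the Cauchy--Schwarz argument of Foschi \cite{F}. To bring an arbitrary extremizer within reach of these estimates, we center it and test its second variation. The idea of combining these two steps is taken from the work of Frank and Lieb \cite{FL} on the Hardy--Littlewood--Sobolev inequality.

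\begin{proof}[Proof of Theorem \ref{modified}]
We begin with the multilinear estimates. The first of them is Foschi's sharp inequality for the one-sheeted cone. Write $Z_{\geq4}:=\sum_{n\geq4}Z_n$.

\begin{claim}\label{multi}
For $F,G,H\in\H$ and $V,W,Z\in\V$,
\begin{align}
\|FGH\|_{L^2(M)}&\leq\|F\|\,\|G\|\,\|H\|,\label{m1}\\
\|VW\|_{L^2(M)}&\leq 5^{-1/2}\|V\|\,\|W\|,\label{m2}\\
|\av_M(VW\overline Z)|&\leq\tfrac1{10}\|V\|\,\|W\|\,\|Z_{\geq4}\|.\label{m3}
\end{align}
\end{claim}

\begin{proof}[Proof of Claim \ref{multi}]
Let $\H_a$ be the space of spherical harmonics of degree $a$, with norm $d_a^{1/2}\|\cdot\|_2$. Its reproducing kernel is $P_a(\omega\cdot\omega')$. Given a set $I$ of $k$-tuples with sum $n$, consider the multiplication map
$$m_n:\bigoplus_{(a_1,\dots,a_k)\in I}\H_{a_1}\otimes\cdots\otimes\H_{a_k}\to L^2(\mathbb S^2).$$
The operator $m_nm_n^*$ has kernel $K_n(\omega\cdot\omega')$, where $K_n=\sum_IP_{a_1}\cdots P_{a_k}$. By the Funk--Hecke formula, it acts on harmonics of degree $\ell$ as multiplication by $\frac12\int_{-1}^1K_nP_\ell$. By Parseval's identity in $T$, it is enough to bound these eigenvalues.

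For \eqref{m1}, let $I$ consist of all triples with sum $n$. The generating function $\sum P_n(y)z^n=(1-2yz+z^2)^{-1/2}$ gives $K_n=P_{n+1}'=d_nP_n+d_{n-2}P_{n-2}+\cdots$. All eigenvalues are therefore $0$ or $1$.

For \eqref{m2} and \eqref{m3}, let $n\geq4$ and let $I$ consist of the pairs with both entries at least $2$. Then
$$K_n(y)=U_n(y)-2P_n(y)-2yP_{n-1}(y),$$
where $U_n$ is the Chebyshev polynomial of the second kind. Only the degrees $\ell=n-2j$ occur; let $\kappa_{n,j}$ be the corresponding eigenvalue. Put $m=n-j\geq j$. The connection formula for Gegenbauer polynomials \cite[\S7.1]{AAR} gives
$$\frac12\int_{-1}^1U_nP_{n-2j}=\frac{w_j}{d_mw_m}.$$
The sequence $d_mw_m$ is increasing, so $\kappa_{n,j}\leq1/d_j\leq1/5$ for $j\geq2$. For $j=0,1$ we use the recurrence $d_{n-1}yP_{n-1}=nP_n+(n-1)P_{n-2}$. With $s:=(\pi d_m/2)^{1/2}\geq1/w_m$, we get
\begin{align*}
\kappa_{n,1}&=\frac1{d_m}\Big(\frac1{2w_m}-\frac{2m}{2m-1}\Big)\leq\frac\pi4\cdot\frac{s-2}{s^2}\leq\frac\pi{32},\\
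\kappa_{n,0}&=\frac1{d_n}\Big(\frac1{w_n}-2-\frac{2n}{2n-1}\Big)\leq\frac\pi2\cdot\frac{s-3}{s^2}\leq\frac\pi{24}.
\end{align*}
This proves \eqref{m2}. Only the component of degree $\ell=n$ pairs with $Z_n$, and $\|Z_n\|_2^2=\|Z_n\|^2/d_n$. Thus \eqref{m3} follows from the Cauchy--Schwarz inequality in $n$ and
$$\frac{\kappa_{n,0}}{d_n}\leq\frac{\pi^2}4\cdot\frac{s-3}{s^4}\leq\frac{\pi^2}{1024}<\frac1{100}.\qedhere$$
\end{proof}

We next split the functional $\Phi$. The binomial formula gives
$$64\widetilde F^6=20|F|^6+\re\big(30e^{iT}F^4\overline F{}^2+12e^{2iT}F^5\overline F+2e^{3iT}F^6\big).$$
The map $(T,\omega)\mapsto(T+\pi,-\omega)$ fixes $F$, changes the sign of $e^{iT}$, and exchanges $\P$ with $\P':=\{\Omega<0\}$. Moreover $\av_M(e^{2iT}F^5\overline F)=0$, because the coefficient of $e^{inT}$ in $e^{2iT}F^5$ is a polynomial in $\omega$ of degree at most $n-2$. It follows that
\begin{equation}\label{Phi1}
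\Phi(F)=20\|F\|_6^6+\re\av_\P\big(30e^{iT}F^4\overline F{}^2+2e^{3iT}F^6\big),
\end{equation}
and that
\begin{equation}\label{Phi2}
\Phi(F)=40\|F\|_6^6-\Psi(F),\qquad\textrm{where }\ \Psi(F):=64\av_{\P'}\widetilde F^6\ \textrm{ is convex.}
\end{equation}

For $V\in\V$ we have $\av_MV^k=0$ for $k=1,2,3$. Expanding $|1+3V+3V^2+V^3|^2$, we obtain $\|1+V\|_6^6=1+\sum_{k=2}^6Q_k(V)$, where
\begin{gather*}
Q_2=9\|V\|_2^2,\qquad Q_3=18\re\av_M(V^2\overline V),\qquad Q_4=9\|V\|_4^4+6\re\av_M(V^3\overline V),\\
Q_5=6\re\av_M(V^3\overline V{}^2),\qquad Q_6=\|V\|_6^6.
\end{gather*}
By Claim \ref{multi} and the Cauchy--Schwarz inequality, $Q_k$ is the diagonal of a real $k$-linear form on $\V$ of norm at most $q_k$, where
\begin{equation}\label{qk}
(q_2,q_3,q_4,q_5,q_6)=(1.8,\ 1.8,\ 3,\ 2.7,\ 1).
\end{equation}
Writing $r:=\|V\|$ and $b:=\|V_{\geq4}\|$, we have more precisely
\begin{equation}\label{Q23}
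Q_2\leq\tfrac95\|V_2\|^2+\tfrac97\|V_3\|^2+b^2\leq1.8r^2-0.8b^2,\qquad Q_3\leq1.8r^2b.
\end{equation}

The convexity assertion is now immediate. For $V\in B$, $H\in\V$ and $\lambda\geq35$, formulas \eqref{Phi2} and \eqref{qk} give
$$\frac{d^2}{ds^2}\Big|_{s=0}E_\lambda(V+sH)\geq\Big(210-40\sum_{k=2}^6k(k-1)q_k10^{2-k}\Big)\|H\|^2=6.12\,\|H\|^2.$$

We also need the first variation $L(V):=\frac d{ds}\big|_{s=0}\Phi(1+sV)$; this is the quantity shown to be nonzero in \cite{N}. By \eqref{Phi1},
$$L(V)=\re\av_\P\big(120e^{iT}V+60e^{iT}\overline V+12e^{3iT}V\big),\qquad V\in\V.$$
Only zonal harmonics contribute. Since $\P=\{|T|<\pi-\rho\}$, for $m\geq1$ we have
$$I(m,n):=\av_\P\big(e^{imT}P_n(\cos\rho)\big)=\frac{(-1)^{m+1}}{\pi m}\int_0^\pi P_n(\cos\rho)\sin(m\rho)\sin\rho\,d\rho.$$
The expansion $P_n(\cos\rho)=\sum_{k=0}^nw_kw_{n-k}\cos((n-2k)\rho)$ yields
$$I(n+3,n)=0,\qquad I(n+1,n)=\frac{(-1)^nw_n}{2(n+1)},\qquad I(n-1,n)=-\frac{(-1)^nw_n}{2(2n-1)},$$
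the last for $n\geq2$. In particular $\Phi(1)=20+30I(1,0)=35$. Hence $\Psi(1)=5$ and $\mathbf S\geq35$. Furthermore $L(V)=\re\langle V,\Lambda\rangle$, where
$$\Lambda:=\sum_{n\geq2}L_ne^{inT}P_n(\cos\rho),\qquad L_n:=(-1)^n\frac{90(n-1)w_n}{(n+1)(2n-1)}.$$
The first six values of $|L_n|$ are $\frac{15}4,\frac{45}{16},\frac{135}{64},\frac{105}{64},\frac{675}{512},\frac{4455}{4096}$, and their squares add up to $32.034\ldots$. For the remaining ones,
$$\sum_{n\geq8}L_n^2\leq\frac{2025}\pi\sum_{n\geq8}\frac1{n(n+1)^2}\leq\frac{2025}\pi\cdot\frac{10}9\sum_{n\geq8}\frac1{n(n+1)(n+2)}=\frac{2250}{144\pi}<4.974.$$
Thus
\begin{equation}\label{Lnorm}
32<\|\Lambda\|^2<37.01,\qquad\textrm{and so}\qquad|L(V)|\leq6.1\|V\|.
\end{equation}

We turn to the task of locating an arbitrary extremizer. The first step removes the phase of its amplitude. It relies on the following theorem of Foschi \cite{F}: the nonzero functions which maximize $\|f\mu\ast f\mu\ast f\mu\|_{L^2(\R^3)}\|f\|_{L^2(\mu)}^{-3}$ are exactly
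\begin{equation}\label{Foschi}
f(\xi)=\exp(\alpha|\xi|+\beta\cdot\xi+\gamma),\qquad\alpha,\gamma\in\C,\quad\beta\in\C^2,\quad|\re\beta|<-\re\alpha.
\end{equation}

\begin{claim}\label{positive}
After a space-time translation and possibly a change of sign, the amplitude of an extremizer is positive almost everywhere.
\end{claim}

\begin{proof}[Proof of Claim \ref{positive}]
Let $\nu:=f\mu$, and let $\check\nu$ be the complex conjugate of its reflection in the origin. By Plancherel's theorem, $\|u\|_6^6$ is a constant multiple of $\|(\nu+\check\nu)^{\ast3}\|_2^2$. We have
\begin{equation}\label{triangle}
|(\nu+\check\nu)^{\ast3}|\leq(|\nu|+|\check\nu|)^{\ast3}\quad\textrm{a.e.}
\end{equation}
So if $f$ is the amplitude of an extremizer, then so is $|f|$, and equality holds in \eqref{triangle} almost everywhere.

Let us check that $|f|>0$ a.e. All terms in the Euler--Lagrange equation for $|f|$ are nonnegative. Keeping only one of them, we find a constant $c>0$ such that
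$$\int|f|h\,d\mu\geq c\int_{\R^3}|\nu|^{\ast3}\cdot(|\nu|^{\ast2}\ast h\mu)\qquad\textrm{for all }0\leq h\in L^2(\mu).$$
The measure $|\nu|^{\ast2}$ is nonzero and absolutely continuous. It therefore dominates a nonzero, bounded, compactly supported function $g\geq0$. The autocorrelation of $g$ is continuous and positive at the origin. Hence, for some $c',\delta>0$,
$$\int|f|h\,d\mu\geq c'\iint_{|p-p'|<\delta}h(p)\,|f(p')|\,d\mu(p)\,d\mu(p').$$
Taking $h$ supported in $\{f=0\}$, we see that the indicator function of this set is locally a.e.\ constant on the cone. Since the cone is connected, $|f|>0$ a.e.

Write $f=\chi|f|$. Equality in \eqref{triangle} implies that $|\nu^{\ast3}|=|\nu|^{\ast3}$ a.e. So $\chi(p_1)\chi(p_2)\chi(p_3)$ agrees a.e.\ with a function of $p_1+p_2+p_3$. Then $\chi e^{-|\xi|}$ gives the same value as $e^{-|\xi|}$ in Foschi's functional, and must be of the form \eqref{Foschi}. As $|\chi|=1$, this means that $\chi=e^{i(\theta+t_0|\xi|+x_0\cdot\xi)}$. After a translation, $\chi=e^{i\theta}$. Inside the forward cone, the terms $\nu^{\ast3}$ and $\nu\ast\nu\ast\check\nu$ are now a.e.\ nonzero, with arguments $3\theta$ and $\theta$. Equality in \eqref{triangle} forces $e^{2i\theta}=1$.
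\end{proof}

The second step is the only one in which the second variation at an extremizer is used.

\begin{claim}\label{close}
Every extremizer is equivalent to $1+V$ for some $V\in\V$ with $\|V\|\leq\frac25$.
\end{claim}

\begin{proof}[Proof of Claim \ref{close}]
Let $\nabla_j$, $j=0,1,2$, be the components of the gradient on $\mathbb S^2$. For $F_n=e^{inT}Y_n$, define $DF_n:=d_nF_n$ and
$$A_j^+F_n:=e^{i(n+1)T}\big((n+1)\omega_jY_n-\nabla_jY_n\big),\qquad A_j^-F_n:=e^{i(n-1)T}\big(n\omega_jY_n+\nabla_jY_n\big).$$
The expressions in parentheses are $d_n$ times the components of $\omega_jY_n$ of degrees $n+1$ and $n-1$. It follows that $A_j^+$ and $A_j^-$ are formally adjoint to each other in $\H$. Since $\omega\cdot\nabla Y_n=0$ and $\|\nabla Y_n\|_2^2=n(n+1)\|Y_n\|_2^2$, we also have
\begin{gather}
\sum_j\omega_j\big(e^{-iT}A_j^+F_n+e^{iT}A_j^-F_n\big)=DF_n,\label{pointwise}\\
\sum_j\big(\|A_j^+F_n\|^2+\|A_j^-F_n\|^2\big)=(d_n^2+2)\|F_n\|^2.\label{Casimir}
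\end{gather}

Let $\G$ be the group generated by translations, Lorentz boosts, rotations and normalized dilations $u\mapsto\lambda^{1/2}u(\lambda\,\cdot)$. It preserves $\|F\|$ and $\Phi(F)$. A computation with \eqref{Penrose} shows that its generators act on $\H$ as follows, where $j=1,2$:
\begin{align*}
t\partial_t+x\cdot\nabla_x+\tfrac12&=\tfrac12(A_0^+-A_0^-),&x_j\partial_t+t\partial_{x_j}&=\tfrac i2(A_j^++A_j^-),\\
\partial_t&=\tfrac i2(A_0^++A_0^-)+\tfrac i2D,&\partial_{x_j}&=-\tfrac12(A_j^+-A_j^-)+\omega_0\nabla_j-\omega_j\nabla_0.
\end{align*}

Given a finitely supported sequence $\phi_n\geq0$, set $J_\phi(F):=\sum\phi_n\|F_n\|^2$. As $g\to\infty$ in $\G$, the functions $gF$ tend weakly to zero.\footnote{By density it suffices to consider $\langle gf,h\rangle$ for amplitudes $f,h\in C_0^\infty(\R^2\setminus\{0\})$. A large boost moves everything outside a narrow sector into another narrow sector. If the boosts stay bounded, a large dilation separates the supports. If both stay bounded, the decay of smooth solutions applies.} Hence $J_\phi$ attains its maximum on each $\G$-orbit. Differentiate at a maximum point $F$ along the six generators above. The operators $iD$ and $\omega_0\nabla_j-\omega_j\nabla_0$ are skew-adjoint and preserve degrees, so they contribute nothing. We obtain the real and imaginary parts of
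\begin{equation}\label{center}
\sum_{n\geq0}(\phi_n-\phi_{n+1})\langle A_j^+F_n,F_{n+1}\rangle=0,\qquad j=0,1,2.
\end{equation}

Fix an extremizer $F^0$ with $\|F^0\|=1$, and an integer $N\geq1$. Choose
$$\psi_n:=\frac{d_n}{d_n^2+2}\ \ (n\leq N),\qquad\psi_n:=0\ \ (n>N),\qquad\phi_n:=\sum_{m\geq n}(\psi_m+\psi_{m+1}),$$
and let $F$ maximize $J_\phi$ on the orbit of $F^0$. As $N\to\infty$ we have $\phi_0\to\infty$, while $\phi_0-\phi_n$ stays bounded for each $n$. Since $\phi_n\leq\phi_0$, and $\phi_n=0$ for $n>N$,
\begin{equation}\label{mass}
\sum_{n\leq N}\|F_n\|^2\geq\frac{J_\phi(F)}{\phi_0}\geq\frac{J_\phi(F^0)}{\phi_0}\to1\qquad\textrm{as }N\to\infty.
\end{equation}

Because $F$ is an extremizer of norm one, its first and second variations give, for $H\in\H$,
\begin{align}
\av_\P(\widetilde F^5\widetilde H)&=\re\langle H,F\rangle\av_\P\widetilde F^6,\label{first}\\
5\av_\P(\widetilde F^4\widetilde H^2)&\leq\|H\|^2\av_\P\widetilde F^6\qquad\textrm{if }\re\langle H,F\rangle=0.\label{second}
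\end{align}
We apply \eqref{second} to the six functions
$$H_j:=(A_j^++A_j^-)G,\qquad H_j':=i(A_j^+-A_j^-)G,\qquad\textrm{where }G:=\sum_n\psi_nF_n.$$
Since $\phi_n-\phi_{n+1}=\psi_n+\psi_{n+1}$, the required orthogonality relations are exactly \eqref{center}. Let
$$\sigma:=\langle DG,F\rangle=\sum_{n\leq N}\frac{d_n^2}{d_n^2+2}\|F_n\|^2.$$
By \eqref{Casimir}, $\sum_j(\|H_j\|^2+\|H_j'\|^2)=2\sigma$. By \eqref{pointwise},
$$DG=\sum_j\big(\omega_j\cos T\,H_j-\omega_j\sin T\,H_j'\big).$$
The six coefficients on the right are real and their squares add up to one. Therefore $(\widetilde{DG})^2\leq\sum_j(\widetilde H_j^2+\widetilde H_j'^2)$ pointwise. Using \eqref{first}, the Cauchy--Schwarz inequality and \eqref{second}, in this order, we get
$$5\sigma^2=5\Big(\frac{\av_\P(\widetilde F^5\,\widetilde{DG})}{\av_\P\widetilde F^6}\Big)^2\leq\frac{5\av_\P(\widetilde F^4(\widetilde{DG})^2)}{\av_\P\widetilde F^6}\leq2\sigma.$$
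Consequently
$$\frac25\geq\sigma\geq\frac13|F_0|^2+\frac9{11}\Big(\sum_{n\leq N}\|F_n\|^2-|F_0|^2\Big).$$
Letting $N\to\infty$ and using \eqref{mass}, we conclude that the maximum of $|F_0|^2$ on the orbit of $F^0$ is at least $\frac{69}{80}$.

By Claim \ref{positive}, we may assume that $F^0$ has a positive amplitude. The amplitude of any point on its orbit is then a positive function times $e^{i(t_0|\xi|+x_0\cdot\xi)}$. Removing this factor is a translation, and by \eqref{F0} it does not decrease $|F_0|$. So the maximum is attained at a point $F$ with $F_0>0$. Relation \eqref{center} with $\phi=(1,0,0,\dots)$ says that $Y_1$ is orthogonal to every $\omega_j$, that is, $F_1=0$. Thus $F/F_0=1+V$, where $V\in\V$ and $\|V\|^2\leq\frac{11}{69}<\frac4{25}$.
\end{proof}

It remains to improve the radius from $\frac25$ to $\frac1{10}$. Let $1+V$ be an extremizer with $V\in\V$ and $0<r=\|V\|\leq\frac25$. The function $s\mapsto\Psi(1+sV)$ is convex. At $s=0$ it has value $5$ and, by \eqref{Phi2}, derivative $-L(V)$. So its value at $s=1$ is at least $5-L(V)$, and its derivative there is at least $-L(V)$. The function $s\mapsto E_{\mathbf S}(sV)$ and its derivative both vanish at $s=1$. Therefore
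\begin{align}
\mathbf S(1+r^2)^3&\leq35+L(V)+40\sum_{k=2}^6Q_k(V),\label{value}\\
6\,\mathbf S\,r^2(1+r^2)^2&\leq L(V)+40\sum_{k=2}^6kQ_k(V).\label{slope}
\end{align}

Insert $\mathbf S\geq35$, \eqref{qk}, \eqref{Q23} and \eqref{Lnorm} into \eqref{value}. Since $72r^2b-32b^2\leq40.5r^4$, the result is
$$33\leq\frac{6.1}r+55.5r^2+108r^3+5r^4.$$
The right-hand side is a convex function of $r>0$. It is less than $29.6$ at $r=\frac14$ and less than $31.2$ at $r=\frac25$. Hence $r<\frac14$. In the same way, \eqref{slope} and $216r^2b-64b^2\leq183r^4$ give
$$66\leq\frac{6.1}r+243r^2+540r^3+30r^4.$$
This right-hand side is also convex. It is less than $64$ at $r=\frac1{10}$ and less than $48.2$ at $r=\frac14$. Hence $r<\frac1{10}$, which proves the first assertion of the theorem.

Finally, we estimate $\mathbf S$. H\"older's inequality gives
$$35+\tfrac16L(V)=64\av_\P\big(\widetilde 1{}^{\,5}\cdot\widetilde{(1+V)}\big)\leq35^{5/6}\,\Phi(1+V)^{1/6}$$
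for every $V\in\V$. Choosing $V=\Lambda/210$ and using \eqref{Lnorm}, we obtain
$$\mathbf S\geq35\Big(1+\frac{\|\Lambda\|^2}{210^2}\Big)^3>35.07.$$
For the upper bound, let $1+V$ be an extremizer with $r<\frac1{10}$. Subtracting $35(1+r^2)^3$ from both sides of \eqref{value} gives
$$\mathbf S-35\leq L(V)-105r^2+40Q_2(V)+72r^2b+15r^4+108r^5+5r^6.$$
Here $72r^2b\leq7.2rb\leq1.3r^2+10b^2$, and the last three terms add up to at most $0.26r^2$. By \eqref{Q23} and \eqref{Lnorm},
$$\mathbf S-35\leq L(V)-31.4\|V_2\|^2-52\sum_{n\geq3}\|V_n\|^2\leq\frac{L_2^2}{4\cdot31.4}+\frac{\|\Lambda\|^2-L_2^2}{4\cdot52}<0.23.\qedhere$$
\end{proof}
\vspace{.5cm}

Besides narrowing \eqref{known} to \eqref{bounds}, Theorem \ref{modified} determines $\mathbf S$ to any desired accuracy. For $\lambda\geq35$, the number $m(\lambda):=\min_BE_\lambda$ is the value of a uniformly convex minimization problem. The difference quotients of $m$ lie between $1$ and $1.01^3$, and $m(\mathbf S)=0$. Therefore the iteration $\lambda\mapsto\lambda-m(\lambda)$, started at $35$, converges to $\mathbf S$ and reduces the error by a factor of more than $30$ at each step. The minimizer of $E_{\mathbf S}$ on $B$ is $V_\star$.

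In space dimensions $d\geq4$, the Strichartz exponent $\frac{2(d+1)}{d-1}$ is not an even integer, and Claims \ref{multi} and \ref{positive} have no direct analogues. The following is not settled by our argument.

\begin{question}
For even $d\geq4$, is the extremizer of the Strichartz inequality for the wave equation on $\R^{1+d}$ unique up to equivalence?
\end{question}

\end{document}
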